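\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb C)}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title[Null-homotopic loops on Heegaard surfaces]{Null-homotopic loops on Heegaard surfaces via fat train tracks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the simple loops on a Heegaard surface of a closed hyperbolic $3$-manifold which are null-homotopic in the manifold have closure of measure zero in $\PML$, and that their stabilizer has a domain of discontinuity of full measure. No assumption on the Hempel distance is needed. The proof uses fat train tracks. It applies to every homomorphism with non-cyclic image from a closed surface group to a torsion-free hyperbolic group.
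\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine the size of the set of simple loops on a Heegaard surface that are null-homotopic in the ambient $3$-manifold. Our main result is:

\medskip
\noindent{\bf Theorem \ref{heegaard}$'$.}
{\it Let $M=V\cup_\Sigma W$ be any Heegaard splitting of a closed orientable hyperbolic $3$-manifold. Let $Z$ be the set of essential simple closed curves on $\Sigma$ which are null-homotopic in $M$. Then the closure of $Z$ in $\PML(\Sigma)$ has measure zero, and the stabilizer of $Z$ in the mapping class group acts properly discontinuously on an open subset of $\PML(\Sigma)$ of full measure.}
\medskip

Here $\PML(\Sigma)$ is the sphere of projective measured laminations with its Lebesgue measure class. The set $Z$ contains the meridians of $V$ and of $W$. It is invariant under the group $\Gamma_0$ generated by those mapping classes which extend to a homeomorphism of $V$, or of $W$, that is homotopic to the identity.

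For a single handlebody the corresponding statements are due to Masur \cite{Ma2} and Kerckhoff \cite{Ke} (see also \cite{Ga}). Minsky \cite[Question 5.4]{Go} asked what happens for two handlebodies, and in particular how $Z$ is related to $\Gamma_0$. The case of $2$-bridge spheres was worked out by Lee and Sakuma \cite{LS}. This led to the questions whether, for splittings of large distance, $\overline Z$ has measure zero and $\Gamma_0$ has a domain of discontinuity of full measure (see \cite{LS}, \cite{OS}). Ohshika and Sakuma \cite{OS} found a non-empty open set disjoint from $Z$, for splittings of large distance and bounded combinatorics. A splitting of distance at least $3$ has a hyperbolic ambient manifold, by \cite{He} and geometrization. So the theorem answers both questions, and it also covers weakly reducible and stabilized splittings.

The theorem follows from a general statement about a closed orientable surface $\Sigma$ of genus $g\ge2$. We write $\ell(\gamma)$ for the length of a curve $\gamma$ in a fixed hyperbolic metric on $\Sigma$, and $\ell_\rho(\gamma)$ for the stable translation length of $\rho(\gamma)$.

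\medskip
\noindent{\bf Theorem \ref{main}.}
{\it Let $G$ be a torsion-free word-hyperbolic group, and let $\rho:\pi_1\Sigma\to G$ be a homomorphism with non-cyclic image. Then almost every point of $\PML(\Sigma)$ has a neighborhood $U$ for which there is $\varepsilon>0$ with
$$\ell_\rho(\gamma)\ge\varepsilon\,\ell(\gamma)$$
for all simple closed curves $\gamma\in U$.}
\medskip

The method comes from Lustig and Moriah \cite{LM}. They introduced {\it fat} train tracks, whose exceptional fibers are closed curves. They showed that a Dehn twist forces curves into a prescribed track for all exponents but four consecutive ones, and they obtained distance bounds from towers of nested tracks. We use a fat train track with a single exceptional fiber, and measure the twisting in the Cayley graph of $G$. The number of exceptional exponents is then bounded independently of $\rho$ (Section 2). Finitely many such tracks suffice for all $\rho$ (Section 3). Because of this uniformity the construction can be repeated at arbitrarily small scales in $\PML(\Sigma)$, which gives the measure statement (Section 4).

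Section 5 contains the applications. The last of these shows that stationary probability measures on the $\PSL$-character variety of $\Sigma$ are carried by the elementary characters.

\section{Fat train tracks and twisting}

Throughout, $\pi=\pi_1\Sigma$, and $\Mod$ is the mapping class group of $\Sigma$. We write $\ML$ and $\PML$ for the spaces of measured and projective measured laminations, and $i(\cdot,\cdot)$ for the intersection number. Simple closed curves are essential and are identified with their geodesic representatives.

Let $\cE$ be a non-empty system of disjoint simple closed geodesics. Let $\cA$ be a maximal system of disjoint, pairwise non-parallel, essential arcs in the surface obtained by cutting $\Sigma$ along $\cE$. Widen the arcs to bands whose ends cover both sides of $\cE$. The result is a fat train track in the sense of \cite[\S3]{LM}, with exceptional fibers $\cE$ and triangles as complementary regions. The position of the cusps along $\cE$ will not matter, so we use the following terminology.

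\begin{definition}
A {\it fat train track} is a pair $\tau=(\cE,\cA)$ as above. It is {\it recurrent} if the arcs can be given positive integer weights with equal sums on the two sides of each curve of $\cE$. A simple closed curve is {\it carried} by $\tau$ if it crosses $\cE$ and is cut by $\cE$ into arcs parallel to members of $\cA$.
\end{definition}

A component $L$ of the preimage of $\cE$ in $\mathbb H^2$ is called a {\it line}, and $e_L$ denotes a generator of its stabilizer in $\pi$. Two lines are {\it joined} if a lift of an arc of $\cA$ connects them. A {\it turn} is a triple $t=(L^-,L,L^+)$ of lines, considered up to the action of $\pi$, where $L^-$ and $L^+$ are joined to $L$ and lie on opposite sides of it.

A lift of a carried curve $\gamma$ crosses a sequence of lines $(L_j)_{j\in\mathbb Z}$. The triples $(L_{j-1},L_j,L_{j+1})$ are the {\it turns of $\gamma$}.

Let $T$ be the product of the right Dehn twists along the curves of $\cE$. For a turn $t=(L^-,L,L^+)$, let $e_t$ be the generator of the stabilizer of $L$ that translates to the right as seen from $L^-$, and put
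$$T^Nt=(L^-,\,L,\,e_t^NL^+).$$
If $\gamma$ is carried by $\tau$, with turns $t_j$, then $T^N\gamma$ is carried by $\tau$, with turns $T^Nt_j$.

\begin{lemma}\label{open}
Let $\tau$ be recurrent. There are a non-empty open set $U_\tau\subset\PML$, a finite set $\cT_\tau$ of turns and a number $R$ with the following property. Every simple closed curve $\gamma\in U_\tau$ is carried by $\tau$, has all its turns in $\cT_\tau$, and satisfies $\ell(\gamma)\le R\,i(\gamma,\cE)$.
\end{lemma}

\begin{proof}
Take parallel copies of the arcs of $\cA$ according to the weights, and connect them across $\cE$. This gives a multicurve $\lambda$ in minimal position with $\cE$. The complement of $\lambda\cup\cE$ consists of disks, and every component of either system crosses the other system. Hence every complete geodesic crosses $\lambda$ or $\cE$ transversely.

Let $\gamma_n$ be simple closed curves converging to $\lambda$ in $\PML$. Any Hausdorff limit of the $\gamma_n$ is a geodesic lamination containing $\lambda$, so none of its leaves crosses $\lambda$. If the $\gamma_n$ contained longer and longer segments not crossing $\cE$, such a limit would have a leaf crossing neither $\lambda$ nor $\cE$. So there are a neighborhood $U_\tau$ of $\lambda$ and a number $R$ such that $\cE$ cuts every curve of $U_\tau$ into arcs of length at most $R$.

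These arcs fall into finitely many parallelism classes. By maximality of $\cA$, an arc whose class is not in $\cA$ crosses $\lambda$. The same limit argument shows that such classes do not occur once $U_\tau$ is small enough.

Finally, the three lines of a turn of $\gamma$ meet a segment of length at most $2R$. Up to the action of $\pi$ there are finitely many such triples.
\end{proof}

Now let $X$ be a proper geodesic $\delta$-hyperbolic space. An isometry $h$ is {\it loxodromic} if its stable translation length $|h|$ is positive. An {\it axis} of $h$ is then any geodesic joining its two fixed points at infinity. {\it Projection} means nearest point projection. The projection of one axis to another is bounded if the two have no common endpoint.

There is a constant $\Delta>0$, depending only on $\delta$, for which the following standard facts hold (see \cite{BH}, \cite{GH}).

\begin{enumerate}
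\item[(H1)] Let $y,z$ project to points $p,q$ of a geodesic $A$. Then $d(y,x)\ge d(y,p)+d(p,x)-\Delta$ for all $x\in A$. If $d(p,q)\ge\Delta$, then
$$d(y,z)\ge d(y,p)+d(p,q)+d(q,z)-\Delta .$$
\item[(H2)] Suppose a sequence $(x_j)$ satisfies $d(x_j,x_{j+1})\ge4\Delta$ and has Gromov products $(x_{j-1}\,|\,x_{j+1})_{x_j}\le\Delta$ for all $j$. Then $d(x_0,x_n)\ge n$ for all $n$.
\item[(H3)] Two axes of $h$ stay within $\Delta$ of each other. Identify an axis with $\mathbb R$, oriented in the direction of $h$. For all $N$ and $y$, the projection of $h^Ny$ is within $\Delta$ of the projection of $y$ shifted by $N|h|$.
\end{enumerate}

Let $\rho$ be a homomorphism from $\pi$ to the isometry group of $X$, and put $\ell_\rho(\gamma)=|\rho(\gamma)|$.

\begin{definition}\label{omega}
Let $\Omega(\rho)\subset\PML$ be the set of points which have a neighborhood $U$ such that $\ell_\rho(\gamma)/\ell(\gamma)$ has a positive lower bound on the simple closed curves $\gamma\in U$. Put $\Lambda(\rho)=\PML\smallsetminus\Omega(\rho)$.
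\end{definition}

The set $\Lambda(\rho)$ is closed and contains all simple closed curves in the kernel of $\rho$. A fixed $\varphi\in\Mod$ changes lengths by a bounded factor, so
\begin{equation}\label{equivariance}
\Lambda(\rho\circ\varphi_*)=\varphi^{-1}\Lambda(\rho).
\end{equation}

\begin{definition}
The track $\tau$ is {\it adapted} to $\rho$ if, for any two joined lines $L$ and $L'$, the isometries $\rho(e_L)$ and $\rho(e_{L'})$ are loxodromic and have no common fixed point at infinity.

In this case a turn $(L^-,L,L^+)$ is {\it straight} if the following holds for every choice of axes $A^-,A,A^+$ of $\rho(e_{L^-}),\rho(e_L),\rho(e_{L^+})$. There is a point $x\in A$ such that the projections of $A^-$ and $A^+$ to $A$ lie on opposite sides of $x$, at distance at least $5\Delta$ from it.
\end{definition}

\begin{lemma}\label{straight}
Let $\tau$ be adapted to $\rho$. If $\gamma$ is carried by $\tau$ and all its turns are straight, then $\ell_\rho(\gamma)\ge i(\gamma,\cE)$.
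\end{lemma}

\begin{proof}
Let $n=i(\gamma,\cE)$. Let $(L_j)$ be the lines crossed by a lift of $\gamma$, so that $L_{j+n}=\gamma L_j$. Choose axes $A_j$ of $\rho(e_{L_j})$ with $A_{j+n}=\rho(\gamma)A_j$. Then choose points $x_j\in A_j$ as in the definition of a straight turn, with $x_{j+n}=\rho(\gamma)x_j$.

The points $x_{j-1}$ and $x_{j+1}$ project to opposite sides of $x_j$ on $A_j$, at distance at least $5\Delta$ from $x_j$. By (H1) we have $d(x_j,x_{j\pm1})\ge4\Delta$ and $(x_{j-1}\,|\,x_{j+1})_{x_j}\le\Delta$. So (H2) gives $d(x_0,\rho(\gamma)^kx_0)\ge kn$ for all $k\geq1$.
\end{proof}

The next lemma is the counterpart of the count of exceptional exponents in \cite[Proposition 3.12]{LM}. It can also be seen as a quantitative form of Baumslag's lemma \cite{Ba}.

\begin{lemma}\label{exceptions}
Let $\tau$ be adapted to $\rho$, let $t$ be a turn, and put $h=\rho(e_t)$. Suppose that, for some choice of axes, the projections of $A^-$ and $A^+$ to $A$ have diameter at most $B$. Then the integers $N$ for which $T^Nt$ is not straight lie in an interval of length $(2B+C)/|h|$, where $C$ depends only on $\delta$.
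\end{lemma}

\begin{proof}
Identify $A$ with $\mathbb R$. The two projections lie in intervals of length $B$, with midpoints $s^-$ and $s^+$. Passing to $T^Nt$ replaces $A^+$ by $h^NA^+$. By (H3) this shifts the second interval by $N|h|$, up to an error $\Delta$. Other choices of axes change the projections by an amount bounded in terms of $\delta$. Hence, for a suitable $C$, the turn $T^Nt$ is straight whenever
$$\big|\,s^++N|h|-s^-\big|>B+C/2. \qedhere$$
\end{proof}

Let $G$ be a torsion-free word-hyperbolic group, acting on a Cayley graph $X$. Every $h\ne1$ is loxodromic, and $|h|\ge\varepsilon_G$ for a constant $\varepsilon_G>0$. The centralizer of $h$ is infinite cyclic and malnormal. Two non-trivial elements have a common fixed point at infinity if and only if they commute (see \cite[III.$\Gamma$.3]{BH}, \cite{GH}).

\begin{lemma}\label{overlap}
There is a constant $\kappa$, depending only on $G$ and $X$, with the following property. If $h,h'\in G$ do not commute and $|h|=|h'|$, then the projection of an axis of $h'$ to an axis of $h$ has diameter at most $\kappa|h|$.
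\end{lemma}

\begin{proof}
The constants $C_1,C_2$ below depend only on $\delta$. Let $m\ge1$, and suppose that the projection has diameter greater than $m|h|+C_1$. For suitable $C_1$, the two axes then fellow travel along a segment of length $m|h|$. After inverting $h'$ if necessary, both elements translate this segment in the same direction.

Let $x$ be a vertex near the start of the segment. By (H3),
$$d(h^jx,h'^jx)\le C_2\qquad\text{for } 0\le j\le m .$$
Take for $m$ the number of elements in a ball of radius $C_2$ in $G$. Then two of the elements $h^{-j}h'^j$ coincide, so $h^k=h'^k$ for some $k>0$. Thus $h$ and $h'$ lie in the cyclic centralizer of $h^k$, a contradiction.

The diameter is therefore at most $m|h|+C_1\le(m+C_1/\varepsilon_G)|h|$.
\end{proof}

\begin{proposition}\label{twist}
Let $\tau=(\cE,\cA)$ be a recurrent fat train track.
\begin{enumerate}
\item[(a)] If $\tau$ is adapted to $\rho$, then $T^NU_\tau\subset\Omega(\rho)$ for all but finitely many $N$.
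\item[(b)] Suppose that $\cE$ is a single curve and that $G$ is torsion-free and word-hyperbolic. There is a number $n=n(\tau,G)$ such that, for every $\rho:\pi\to G$ to which $\tau$ is adapted, $T^NU_\tau\subset\Omega(\rho)$ for some $N\in\{0,\dots,n\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $T^Nt$ is straight for all $t\in\cT_\tau$. For every simple closed curve $\gamma\in U_\tau$, Lemmas \ref{straight} and \ref{open} give
$$\ell_\rho(T^N\gamma)\ge i(\gamma,\cE)\ge\ell(\gamma)/R .$$
For fixed $N$ the ratio $\ell(T^N\gamma)/\ell(\gamma)$ is bounded, so $T^NU_\tau\subset\Omega(\rho)$. By Lemma \ref{exceptions} each of the finitely many turns in $\cT_\tau$ excludes finitely many $N$. This proves (a).

In case (b) all the elements $e_L$ are conjugate up to inversion, so their images have the same translation length. By Lemma \ref{overlap} we can take $B=\kappa|h|$ in Lemma \ref{exceptions}. Each turn then excludes at most $1+2\kappa+C/\varepsilon_G$ exponents, and this number does not depend on $\rho$.
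\end{proof}

\begin{remark}
Part (b) is the reason for using only one exceptional fiber. If there are several, their images may have very different translation lengths, and the ratio $B/|h|$ is no longer controlled.
\end{remark}

\section{Adapted train tracks}

In this section we construct adapted tracks with one exceptional fiber. Only the following algebraic properties of the target group are used.

\begin{definition}\label{csa}
A group $Q$ is {\it admissible} if it is non-abelian and torsion-free, and if for all $x,y,z\in Q$ with $x\ne1$:
\begin{enumerate}
\item $[x,y]=[x,z]=1$ implies $[y,z]=1$;
\item $[x,yxy^{-1}]=1$ implies $[x,y]=1$.
\end{enumerate}
A {\it color} is the centralizer of a non-trivial element of $Q$.
\end{definition}

These are the torsion-free non-abelian CSA groups. Every non-cyclic subgroup of a torsion-free hyperbolic group is admissible.

By (1), colors are abelian and distinct colors intersect trivially. By (2), an element which normalizes a color belongs to it. Consequently:
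\begin{equation}\label{twocolors}
\text{an element which preserves a set of two distinct colors is trivial.}
\end{equation}
Indeed, its square lies in both colors, and $Q$ is torsion-free.

Let $\rho:\pi\to Q$ be a homomorphism onto an admissible group. We say that $\tau$ is {\it adapted} to $\rho$ if $\rho(e_L)$ and $\rho(e_{L'})$ do not commute whenever $L$ and $L'$ are joined. For subgroups of torsion-free hyperbolic groups this agrees with the definition in Section 2.

\begin{lemma}\label{polygon}
Suppose that the vertices of a polygon are colored with at least three colors, and that adjacent vertices have different colors. Then the polygon can be triangulated by diagonals whose ends have different colors.
\end{lemma}

\begin{proof}
If some color occurs only once, take all diagonals from the vertex with that color. Otherwise choose three consecutive vertices with three different colors. These exist, since otherwise two colors would alternate around the polygon. Cut off the middle vertex by a diagonal. Its color still occurs in the remaining polygon, so we can use induction.
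\end{proof}

The next proof is similar in spirit to the construction of generic triangulations for framed local systems by Allegretti and Bridgeland \cite{AB}.

\begin{proposition}\label{existence}
For every homomorphism $\rho$ of $\pi$ onto an admissible group $Q$, there is a recurrent fat train track adapted to $\rho$ whose system $\cE$ is a single curve.
\end{proposition}

\begin{proof}
(I.) We first find the curve. The group $\pi$ is generated by non-separating simple loops, so one such loop $a$ has $\rho(a)\ne1$. Also, $\pi$ is generated by $a$ together with the simple loops which cross $a$ exactly once, at the base point. The centralizer of $\rho(a)$ is abelian and $Q$ is not. Hence one of these loops, say $b$, satisfies $\rho([a,b])\ne1$.

Let $E$ be the boundary of a regular neighborhood of $a\cup b$. It is separating and $\rho(E)\ne1$. Put $\cE=\{E\}$.

\smallskip
(II.) Let $S$ be either side of $E$. Since $E$ is a product of commutators in $\pi_1S$, the group $\rho(\pi_1S)$ is non-abelian.

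Assign to each line $L$ the color containing $\rho(e_L)$. This assignment is equivariant, where $\pi$ acts on colors by conjugation through $\rho$. Call an arc in $S$ {\it good} if a lift of it connects lines of different colors. We need a maximal arc system of $S$ made of good arcs.

Suppose that a system of arcs cuts $S$ into a single disk. We regard a lift of this disk as a polygon whose sides are lifts of the arcs and whose vertices are the lines it touches. The elements which pair its sides generate $\pi_1S$.

Take any such system. Each of its arcs is non-separating. If none of them were good, all vertices of the polygon would have the same color. The images of the side pairings would normalize this color, so $\rho(\pi_1S)$ would be abelian. Hence $S$ contains a good non-separating arc.

Now suppose that we have a non-empty system of disjoint good arcs, and that the surface $S'$ obtained by cutting along them is connected but not a disk. Then $S'$ contains a non-separating arc from a point of $E$ to an interior point of a copy $\sigma$ of one of the chosen arcs. Slide its second endpoint along $\sigma$, in either direction, until it reaches $E$. This gives two non-separating arcs in $S'$.

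Suitable lifts of these two arcs start on the same line and end on the two lines connected by a lift of $\sigma$. The latter have different colors, so at least one of the two arcs is good. Add it to the system. After finitely many steps we have cut $S$ into a single disk along good arcs.

Adjacent vertices of the resulting polygon have different colors. If only two colors occurred, then every side would carry both of them, and every side pairing would preserve this pair. By \eqref{twocolors} the group $\rho(\pi_1S)$ would be trivial. So at least three colors occur, and Lemma \ref{polygon} completes our system to a maximal system of good arcs.

\smallskip
(III.) Let $\cA$ be the union of the systems found on the two sides of $E$. Then $(\cE,\cA)$ is adapted to $\rho$. It is recurrent: give each arc a weight equal to the number of arcs on the other side of $E$.
\end{proof}

\begin{corollary}\label{finite}
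There are finitely many recurrent fat train tracks $\tau_1,\dots,\tau_k$ on $\Sigma$, each with a single exceptional fiber, such that for every homomorphism of $\pi$ onto an admissible group one of them is adapted to it.
\end{corollary}

\begin{proof}
We use the compactness of the space of marked groups (compare \cite{CG}). Let $\mathcal N\subset\{0,1\}^\pi$ be the set of normal subgroups $K$ for which $\pi/K$ is admissible.

The quotient $\pi/K$ is non-abelian if and only if $K$ omits one of the finitely many commutators of generators of $\pi$. This is an open and closed condition. The other requirements, including that $K$ be a normal subgroup, are conjunctions of conditions each involving finitely many elements of $\pi$. They are therefore closed, and $\mathcal N$ is compact.

A track $\tau$ is adapted to $\pi\to\pi/K$ if and only if $K$ omits finitely many elements $[e_L,e_{L'}]$, one for each arc of $\tau$. This is an open condition on $K$. By Proposition \ref{existence} the open sets coming from recurrent tracks with one exceptional fiber cover $\mathcal N$. Take a finite subcover.
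\end{proof}

\section{The measure of $\Lambda(\rho)$}

Let $\mu$ be the Thurston measure on $\ML$. It is $\Mod$-invariant, locally finite, positive on open sets, and homogeneous of degree $6g-6$. A subset of $\PML$ has measure zero if its cone in $\ML$ is $\mu$-null.

A pair $(\lambda,\eta)\in\ML\times\ML$ {\it fills} if $i(\lambda,\zeta)+i(\eta,\zeta)>0$ for all $\zeta\ne0$. The set $\cF$ of filling pairs is open. We use two classical theorems.

\begin{enumerate}
\item[(M1)] Almost every $\lambda\in\ML$ is filling and uniquely ergodic, so that $i(\lambda,\zeta)=0$ only for multiples $\zeta$ of $\lambda$ \cite{Ma1}.
\item[(M2)] The group $\Mod$ acts properly discontinuously on $\cF$. The quotient by $\Mod$ of $\cF_1=\{(\lambda,\eta)\in\cF : i(\lambda,\eta)\le1\}$ has finite $\mu\times\mu$-measure \cite{Ma1}, \cite{Ve}.
\end{enumerate}

In (M2) one identifies $\cF$ with the bundle of non-zero quadratic differentials over Teichm\"uller space \cite{GM}, so that $i(\lambda,\eta)$ is the area. The Teichm\"uller flow
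$$g_t(\lambda,\eta)=(e^t\lambda,e^{-t}\eta)$$
preserves $\cF_1$ and $\mu\times\mu$, and it commutes with $\Mod$.

The next proposition follows Kerckhoff's strategy \cite{Ke} of excluding a definite proportion of laminations at arbitrarily deep levels of a tower of train tracks. We let the recurrence of $g_t$ choose the levels.

\begin{proposition}\label{null}
Let $\Lambda\subset\PML$ be closed. Suppose that there are non-empty open sets $U_1,\dots,U_m\subset\PML$ such that, for every $\varphi\in\Mod$, one of the sets $\varphi U_j$ is disjoint from $\Lambda$. Then $\Lambda$ has measure zero.
\end{proposition}

\begin{proof}
Let $\hat\Lambda\subset\ML$ be the closed cone over $\Lambda$, including $0$. Assume that $\mu(\hat\Lambda)>0$.

Fix a lamination $\eta_0$ as in (M1). Choose a compact set $D_0\subset\hat\Lambda$ of positive measure which consists of laminations as in (M1). For $1\le j\le m$ choose a compact set $D_j$ of positive measure in the cone over $U_j$. We can arrange that $D=D_0\cup\dots\cup D_m$ contains no multiple of $\eta_0$, so that $D\times\{\eta_0\}\subset\cF$. After scaling down $\eta_0$, it has a compact neighborhood $D'$ such that $A=D\times D'$ lies in $\cF_1$.

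Put $\theta=\min_j\mu(D_j)/\mu(D_0)>0$. By proper discontinuity there is a number $P$ such that no point lies in $\varphi A$ for more than $P$ elements $\varphi$.

The image of $A_0=D_0\times D'$ in $\cF_1/\Mod$ has positive measure, and the total measure is finite. By Khintchine's recurrence theorem there are $c>0$ and an unbounded set of times $t>0$ for which
$$(\mu\times\mu)\Big(A_0\cap\bigcup_\varphi g_{-t}\varphi A_0\Big)\ge c .$$

Fix such a $t$. Put $D'_\varphi=D'\cap e^t\varphi D'$. Let $\Phi_t$ be the set of those $\varphi$ for which both $D_0\cap e^{-t}\varphi D_0$ and $D'_\varphi$ are non-empty. Then
$$\sum_{\varphi\in\Phi_t}\mu(e^{-t}\varphi D_0)\,\mu(D'_\varphi)\ge c .$$
For $\varphi\in\Phi_t$ choose $j$ with $\varphi U_j\cap\Lambda=\emptyset$, and put $H_\varphi=e^{-t}\varphi D_j$. Then $\mu(H_\varphi)\ge\theta\,\mu(e^{-t}\varphi D_0)$. The set $H_\varphi\times D'_\varphi$ is contained in $g_{-t}\varphi A$, so no point lies in more than $P$ of these products. Hence the set $H(t)=\bigcup_{\varphi\in\Phi_t}H_\varphi$ satisfies
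\begin{equation}\label{holes}
H(t)\cap\hat\Lambda=\emptyset\qquad\text{and}\qquad\mu(H(t))\ge\frac{\theta c}{P\,\mu(D')}.
\end{equation}

We now show that $H(t)$ is close to $\hat\Lambda$. Let $\zeta\in H_\varphi$, and pick $\lambda\in D_0\cap e^{-t}\varphi D_0$ and $\eta\in D'_\varphi$. With $C'$ the maximum of $i$ on $D\times D$, we have
$$i(\zeta,\lambda)\le C'e^{-2t}\qquad\text{and}\qquad i(\zeta,\eta)\le1 .$$
The pair $(\lambda,\eta)$ lies in the compact set $A_0\subset\cF$. So these inequalities confine all the sets $H(t)$ to one compact set $K\subset\ML$.

Any limit of points $\zeta_t\in H(t)$, with $t\to\infty$, has intersection number zero with some $\lambda\in D_0$. By the choice of $D_0$ it is a multiple of $\lambda$, and hence lies in $\hat\Lambda$. Thus every neighborhood of the compact set $K\cap\hat\Lambda$ contains $H(t)$ for large $t$. Since $H(t)$ is disjoint from $\hat\Lambda$, it follows that $\mu(H(t))\to0$. This contradicts \eqref{holes}.
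\end{proof}

\begin{theorem}\label{main}
Let $G$ be a torsion-free word-hyperbolic group, and let $\rho:\pi_1\Sigma\to G$ be a homomorphism with non-cyclic image. Then the open set $\Omega(\rho)\subset\PML$ has full measure.
\end{theorem}

\begin{proof}
Let $\tau_1,\dots,\tau_k$ be the tracks of Corollary \ref{finite}, and let $T_i$ be the Dehn twist along the exceptional fiber of $\tau_i$. Consider the finitely many open sets
$$T_i^NU_{\tau_i},\qquad 1\le i\le k,\quad 0\le N\le n(\tau_i,G).$$
For any $\varphi\in\Mod$ the homomorphism $\rho\circ\varphi_*$ has admissible image, so some $\tau_i$ is adapted to it. By Proposition \ref{twist}(b), one of the listed sets is disjoint from $\Lambda(\rho\circ\varphi_*)$. By \eqref{equivariance}, its image under $\varphi$ is disjoint from $\Lambda(\rho)$. Proposition \ref{null} now shows that $\Lambda(\rho)$ has measure zero.
\end{proof}

\section{Applications}

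\subsection*{5.A. Application 1: Heegaard splittings}

\begin{theorem}\label{heegaard}
Let $M=V\cup_\Sigma W$ be a Heegaard splitting of a closed orientable $3$-manifold. Assume that $M$ is hyperbolic or, more generally, that $\pi_1M$ maps onto a non-cyclic torsion-free word-hyperbolic group. Let $Z$ be the set of simple closed curves on $\Sigma$ that are null-homotopic in $M$, and let $\Gamma$ be its stabilizer in $\Mod$. Then:
\begin{enumerate}
\item[(a)] The closure $\overline Z\subset\PML$ has measure zero.
\item[(b)] There is an open set $\Omega\subset\PML$ of full measure such that each compact subset of $\Omega$ contains only finitely many simple closed curves in any given free homotopy class of $M$.
\item[(c)] The group $\Gamma$, and in particular its subgroup $\Gamma_0$, acts properly discontinuously on an open subset of $\PML$ of full measure.
\end{enumerate}
\end{theorem}

\begin{proof}
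The map $\pi_1\Sigma\to\pi_1M$ is onto. Let $\rho$ be its composition with the given quotient map. Then $\overline Z\subset\Lambda(\rho)$, and Theorem \ref{main} gives (a).

Curves which are homotopic in $M$ have the same value of $\ell_\rho$. On a compact subset of $\Omega=\Omega(\rho)$, a bound for $\ell_\rho$ gives a bound for $\ell$. This proves (b).

For (c) we use the argument of \cite{Ma2} and \cite{MP}. Let
$$\mathcal O=\{x\in\PML : i(x,\zeta)>0\text{ for all }\zeta\in\overline Z\}.$$
This set is open and $\Gamma$-invariant. By (a) and (M1) it has full measure.

Suppose that the action on $\mathcal O$ is not properly discontinuous. Then there are distinct $\varphi_n\in\Gamma$ and points $x_n\to x\in\mathcal O$ with $\varphi_nx_n\to y\in\mathcal O$. Represent $x_n$, $x$ and $y$ by measured laminations of length $1$. After passing to a subsequence, and possibly replacing the $\varphi_n$ by their inverses and exchanging $x$ and $y$, we may assume that $\ell(\varphi_nx_n)\ge1$.

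Choose finitely many meridians of $V$ which together fill $\Sigma$. Since the $\varphi_n$ are distinct, one of these meridians, $d$, satisfies $\ell(\varphi_nd)\to\infty$ along a subsequence. We may assume that $\varphi_nd/\ell(\varphi_nd)$ converges to a lamination $\zeta$, whose class lies in $\overline Z$. Then
$$i(\zeta,y)=\lim_n\frac{i(d,x_n)}{\ell(\varphi_nd)\,\ell(\varphi_nx_n)}=0 ,$$
which contradicts $y\in\mathcal O$.
\end{proof}

\begin{remark}
Some hypothesis on $\pi_1M$ is necessary. If $\pi_1M$ is finite, then $\Gamma$ has finite index in $\Mod$. If $\pi_1M$ is abelian, then $\Gamma$ contains the Torelli group. In both cases $\Gamma$ contains an infinite normal subgroup of $\Mod$. Such a subgroup acts minimally on $\PML$ \cite{MP}, so $Z$ is dense.
\end{remark}

Applied to the map from $\pi_1\Sigma$ to the free group $\pi_1V$, Theorem \ref{main} gives back Kerckhoff's theorem. The open set of \cite{OS} is obtained from a geometric model of $M$, and this is where large distance and bounded combinatorics are needed. That set has the additional property that distinct simple curves in it are not homotopic in $M$, whereas (b) gives only finiteness. We do not address the other part of Minsky's question, namely whether every curve of $Z$ is a $\Gamma_0$-translate of a meridian.

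\subsection*{5.B. Application 2: counting simple closed curves}

\begin{corollary}
Let $\rho$ be as in Theorem \ref{main}. For every $\alpha>0$ there is $\varepsilon>0$ such that, for all large $L$, the inequality $\ell_\rho(\gamma)\ge\varepsilon\,\ell(\gamma)$ holds for a proportion at least $1-\alpha$ of the simple closed geodesics of length at most $L$.
\end{corollary}

\begin{proof}
Let $\beta>0$. By Theorem \ref{main} we can choose an open set $U$, with closure in $\Omega(\rho)$, such that
$$F=\{\lambda\in\ML : \ell(\lambda)\le1,\ [\lambda]\notin U\}\cup\{0\}$$
has $\mu(F)<\beta$. By compactness one constant $\varepsilon$ works for all curves in $U$.

The measure $\mu$ is the scaling limit of the counting measure on integral multicurves, and $F$ is compact. So for large $L$ at most $\beta L^{6g-6}$ simple closed geodesics of length at most $L$ lie outside $U$. The total number of simple closed geodesics of length at most $L$ is asymptotic to $c_\Sigma L^{6g-6}$, with $c_\Sigma>0$ \cite{Mi}. Take $\beta<\alpha c_\Sigma$.
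\end{proof}

\subsection*{5.C. Application 3: stationary measures on character varieties}

A representation $\rho:\pi\to\PSL$ is {\it non-elementary} if its image has no finite orbit in $\mathbb H^3\cup\partial\mathbb H^3$. It need not be discrete. The group $\Mod$ acts on the character variety by precomposition.

\begin{theorem}
Let $p$ be a probability measure on $\Mod$ whose support generates $\Mod$ as a semigroup. Then every $p$-stationary probability measure on the $\PSL$-character variety of $\Sigma$ gives measure zero to the set of non-elementary characters.
\end{theorem}

\begin{proof}
Let $\rho$ be non-elementary. Gallo, Kapovich and Marden \cite{GKM} proved that there is a pants decomposition $\cE$ of $\Sigma$ such that $\rho$ maps the fundamental group of each pair of pants isomorphically onto a Schottky group. Let $\cA$ consist of the three seams of each pair of pants. Then $(\cE,\cA)$ is a complete fat train track in the sense of \cite{LM}. It is recurrent, with all weights equal to $1$. It is adapted to $\rho$, because non-commuting elements of a Schottky group are loxodromic and have no common fixed point. By Proposition \ref{twist}(a), with $X=\mathbb H^3$, the set $\Omega(\rho)$ is non-empty.

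Let $w_n=\varphi_1\cdots\varphi_n$ be the random walk with law $p$, and fix a simple closed curve $\gamma$. By Kaimanovich and Masur \cite{KM}, the orbit of a point of Teichm\"uller space under $w_n$ converges almost surely to a filling, uniquely ergodic lamination $\xi\in\PML$, and the law of $\xi$ is $p$-stationary. The curve $w_n\gamma$ has constant length at the $n$-th point of this orbit. It follows that $w_n\gamma\to\xi$, and hence that $\ell(w_n\gamma)\to\infty$.

The support of the law of $\xi$ is $\Mod$-invariant, so it is all of $\PML$. Thus $\xi\in\Omega(\rho)$ with positive probability, and in that event
$$\ell_{\rho\circ w_n}(\gamma)=\ell_\rho(w_n\gamma)\longrightarrow\infty .$$

Now let the character of $\rho$ be distributed according to a stationary probability measure, independently of the walk. The real random variables $\ell_{\rho\circ w_n}(\gamma)$ then all have the same law, so they tend to infinity with probability zero. Hence $\rho$ is almost surely elementary.
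\end{proof}

For the one-holed torus and the four-holed sphere, stationary measures were classified by Cantat, Dupont and Martin-Baillon \cite{CDM}. The theorem above treats closed surfaces of every genus $g\geq2$, but it says nothing about measures on the unitary characters. For indiscrete $\rho$ the proof shows only that $\Omega(\rho)$ is non-empty, since Lemma \ref{overlap} is not available.

\end{document}
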